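\documentclass[11pt,a4paper]{article}
\usepackage{geometry}
\usepackage[utf8]{inputenc}
\usepackage{parskip}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{esint}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\tilde{\mathcal M}}
\newcommand{\uW}{\underline W}
\newcommand{\uJ}{\underline J}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
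\numberwithin{equation}{section}

\begin{document}

\title{Existence and regularity of optimal almost isometric immersions of thin non-Euclidean bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

A body which has grown, swollen or flowed plastically carries a metric that usually cannot be realized in the surrounding space. In non-Euclidean elasticity its shape is described by the map which comes closest to an isometry. For thin bodies the infimum of the corresponding energy is well studied, see \cite{LP,KS,MS} for Euclidean targets. For curved targets, Kr\"omer and M\"uller have computed its leading order for small balls \cite{KMballs} and for geodesic tubes \cite{KM}.

These results concern infima and almost minimizers, and they leave open whether an optimal map exists. The model density $\dist^2(\cdot,SO(n))$ is not rank-one convex, so the direct method does not apply. This difficulty is a basic one in nonlinear elasticity. Minimizers exist for coercive polyconvex densities \cite{Ball77}. For densities which blow up under complete compression, Ball \cite{Ball02} asks whether a weaker convexity condition suffices, whether minimizers are smooth, whether they solve the Euler--Lagrange equations, and whether their Jacobian is bounded away from zero. We answer these questions affirmatively for rods, plates and shells with free boundary in the bending regime, where displacements and rotations are large. No convexity is needed.

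Let $(\M,g)$ and $(\N,\tilde g)$ be smooth oriented Riemannian manifolds of dimension $n\ge2$, where $\N$ is either closed or equal to $\R^n$. Let $S\subset\M$ be a compact curve or surface of positive codimension, possibly with boundary, and let $\Omega_h^*$ be the normal tube of radius $h$ around $S$. For $u:\Omega_h^*\to\N$ we consider
\begin{align}
E_h(u)&\coloneqq\fint_{\Omega_h^*}\dist^2(du,SO(g,\tilde g))\,d\vol_g,\label{eq:Eh}\\
J_h(u)&\coloneqq\fint_{\Omega_h^*}W(du)+h^2V_h(p,u)\,d\vol_g.\label{eq:Jh}
\end{align}
Here $SO(g,\tilde g)$ is the set of orientation preserving isometries $T_p\M\to T_{u(p)}\N$, and $V_h$ is the potential of a body force, which need not be small. The density $W$ is frame indifferent and isotropic, vanishes on $SO(n)$, is smooth near $SO(n)$, and satisfies $W\ge c\dist^2(\cdot,SO(n))$. Otherwise it is arbitrary. In particular it may be infinite for $\det F\le0$. We assume that
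\begin{equation}\label{eq:bending}
\inf_uE_h(u)=\mathcal O(h^2).
\end{equation}
This always holds for curves. For surfaces and $n=3$ it means that $S$ has a $W^{2,2}$ isometric immersion into $\N$.

Our main result, Theorem~\ref{thm:main}, states that for all small $h$ the functional $J_h$ attains its infimum on $W^{1,2}(\Omega_h^*;\N)$. Every minimizer is an orientation preserving immersion. It is of class $C^{1,1/2}$ up to the boundary, it is smooth away from the edges of $\Omega_h^*$, and it is a classical solution of the equilibrium equations. Moreover, minimizers $u_h$ satisfy
\[
\sup_{\Omega_h^*}\dist(du_h,SO(g,\tilde g))\to0\qquad\text{as }h\to0.
\]
They are embeddings if the minimizers of the limiting rod or shell theory are injective. In particular the infimum studied in \cite{KM} is attained, see Corollary~\ref{cor:tubes}. To our knowledge the theorem is new even for a flat plate in $\R^3$ under dead loads.

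The theorem rests on a criterion which does not refer to thinness, Theorem~\ref{thm:criterion}. Replace $W$ by a smaller density $\uW$ which has quadratic growth and agrees with $W$ near $SO(n)$. Suppose that almost minimizers for $\uW$ have small energy on every ball whose radius is the length scale of the body. Then minimizing sequences for $\uW$ are compact, and their limits have uniformly small strain. These limits do not see the modification, so they also minimize the original functional. In this way we never have to construct a competitor with positive Jacobian.

For rods the hypothesis of the criterion follows from \eqref{eq:bending} by scaling. Surfaces are the critical case. Their total energy is of order $h^n$, which is just enough to produce a strain of order one on a ball of radius $h$. We exclude this by showing that the lower bound in the bending theory survives the removal of any set of small volume fraction. No regularity or nondegeneracy of the limiting minimizers is needed.

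The closest earlier results are of two kinds. For thin bodies, smooth \emph{solutions} were constructed by Mielke \cite{Mielke} for rods, using center manifolds, and by Monneau \cite{Monneau} for periodic plates under small loads. The passage from minimizers to solutions was not available for physical densities, and for this reason Mora and Scardia \cite{MoraScardia} work with a substitute for the Euler--Lagrange equations. For a fixed body and small data, Zhang \cite{Zhang} identified the minimizers of certain polyconvex energies with the solutions given by the implicit function theorem. That approach concerns deformations close to a single rigid motion.

Several ingredients of the proof are borrowed. Lower bounds which match the density near $SO(n)$ were used for the Cauchy--Born rule in \cite{CDKM} and for homogenization under small loads in \cite{NS}. The blow-up scheme is that of Evans and Gariepy \cite{EG}, see also \cite{AF} for nonconvex integrands. We replace quasiconvexity by the rigidity estimate of Friesecke, James and M\"uller \cite{FJM02}, as in the linearization result \cite{DNP}, and we handle the curved target with the lemma of Luckhaus \cite{Luckhaus}. The derivation of the bending theory follows \cite{FJM02,KS}.

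We end with the limitations of the result. Condition \eqref{eq:bending} cannot be omitted, and the theorem fails for $\dim S=4$, see Remark~\ref{rem:sharp}. We do not know whether it holds for $\dim S=3$. Clamped boundaries are not treated. Where a clamped face meets a free one, the strain can be unbounded already in linear elasticity.

\section{Preliminaries}

\subsection{The target manifold and the energy density}

By Nash's theorem we may regard $\N$ as a submanifold of $\R^s$ with the induced metric. If $\N=\R^n$ we take $s=n$. The nearest point projection $\pi$ onto $\N$ is smooth, with bounded derivatives, on a uniform neighborhood of $\N$. For $y\in\N$ the map $P_y\coloneqq D\pi(y)$ is the orthogonal projection onto $T_y\N$. Let $SO_y\subset\R^{s\times n}$ be the set of orientation preserving isometries $\R^n\to T_y\N$. For all $y,y'\in\N$ there is $O\in O(s)$ with
\begin{equation}\label{eq:O}
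O\,SO_{y'}=SO_y,\qquad|O-\Id|\le C\min(|y-y'|,1).
\end{equation}
In particular $(y,F)\mapsto\dist(F,SO_y)$ is Lipschitz on $\N\times\R^{s\times n}$.

We assume that $W:\R^{n\times n}\to[0,\infty]$ is a Borel function such that
\begin{enumerate}
\item[(W1)] $W(RFR')=W(F)$ for all $R,R'\in SO(n)$;
\item[(W2)] $W(\Id)=0$, and $W$ is smooth in a neighborhood of $SO(n)$;
\item[(W3)] $W(F)\ge c_W\dist^2(F,SO(n))$ for some $c_W>0$.
\end{enumerate}
By (W1), $W$ is defined on linear maps between any two oriented $n$-dimensional Euclidean spaces. Examples are $\dist^2(\cdot,SO(n))$ and the St.~Venant--Kirchhoff and compressible neo-Hookean densities, the latter two being set to $\infty$ for $\det F\le0$. We write
\[
Q(G)\coloneqq\tfrac12D^2W(\Id)(G,G)=\mu|\sym G|^2+\tfrac\lambda2(\tr G)^2,\qquad
\mathbb CG\coloneqq2\mu\sym G+\lambda(\tr G)\Id.
\]
By (W3), $Q$ is positive definite on symmetric matrices. Thus $\mu>0$ and $\lambda>-2\mu/n$.

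Fix $\delta_0\in(0,\frac14)$ such that $W$ is smooth where $\dist(F,SO(n))<3\delta_0$. Let $\chi\in[0,1]$ be a smooth function of this distance which equals $1$ up to $\delta_0$ and vanishes from $2\delta_0$ on. With the convention $0\cdot\infty=0$, put
\[
\uW\coloneqq\chi W+(1-\chi)\,c_W\dist^2(\cdot,SO(n)).
\]
Then $\uW$ satisfies (W1)--(W3), and
\begin{gather}
\uW\le W,\qquad\uW(F)=W(F)\quad\text{if }\dist(F,SO(n))\le\delta_0,\label{eq:minorant}\\
\uW\le C\dist^2(\cdot,SO(n)),\qquad|\uW(F)-\uW(F')|\le C(1+|F|+|F'|)\,|F-F'|.\label{eq:growth}
\end{gather}
An underlined functional is always the one obtained by replacing $W$ with $\uW$.

\subsection{Rigidity and interpolation for maps into $\N$}

Let $D\subset\R^n$ be open and convex, of diameter at most $2r$, and suppose that $D$ contains a ball of radius $c_1r$. For $w\in W^{1,2}(D;\R^s)$ and $y\in\N$ we have
\begin{equation}\label{eq:FJM}
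\min_{R\in SO_y}\int_D|Dw-R|^2\,dx\le C(n,c_1)\int_D\dist^2(Dw,SO_y)\,dx.
\end{equation}
For $s=n$ this is \cite[Thm.~3.1]{FJM02}. The constant is invariant under dilations and uniform for uniformly bilipschitz equivalent domains \cite[Thm.~6]{FJM06}. For $s>n$ one applies that result to $P_yw$ and uses $\dist^2(F,SO_y)=\dist^2(P_yF,SO_y)+|F-P_yF|^2$.

\begin{lemma}\label{lem:rigidity}
Let $D$ be as above with $r\le1$. Let $u\in W^{1,2}(D;\N)$ and $e\coloneqq\fint_D\dist^2(Du,SO_u)\,dx$. Then there are $y\in\N$ and $R\in SO_y$ with
\[
\fint_D|u-y|^2\,dx\le Cr^2(1+e),\qquad\fint_D|Du-R|^2\,dx\le C(e+r^2).
\]
\end{lemma}

\begin{proof}
Let $y\in\N$ be closest to the mean of $u$. Since $\fint_D|Du|^2\le C(1+e)$, the first bound follows from the Poincar\'e inequality. By \eqref{eq:O} it implies $\fint_D\dist^2(Du,SO_y)\le C(e+r^2)$. Now use \eqref{eq:FJM}.
\end{proof}

We use the lemma of Luckhaus in the following sequential form.

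\begin{lemma}[{\cite[Lemma 1]{Luckhaus}, see also \cite[Section 2.6]{Simon}}]\label{lem:luckhaus}
Let $K_j\subset\R^s$ be closed sets. Let $v_j,v_j'\in W^{1,2}(\partial B_\rho;K_j)$ have bounded Dirichlet integrals, and let $v_j-v_j'\to0$ in $L^2$. Then there are $\gamma_j\downarrow0$ and $\tilde v_j\in W^{1,2}(B_\rho\setminus B_{(1-\gamma_j)\rho};\R^s)$ such that $\tilde v_j(x)=v_j(x)$ and $\tilde v_j((1-\gamma_j)x)=v_j'(x)$ for $x\in\partial B_\rho$, and
\[
\|D\tilde v_j\|_{L^2}\to0,\qquad\|\dist(\tilde v_j,K_j)\|_{L^\infty}\to0.
\]
\end{lemma}

\subsection{Domains with edges}

Let $\Gamma\coloneqq\{x\in\R^n:x_1>0,\ x_2>0\}$. For $a\in\overline\Gamma$ set
\[
D_r^a\coloneqq B_r(0)\cap(\Gamma-a).
\]
These sets are convex and contain a ball of radius $r/4$. They include balls, half balls and quarter balls. We write $(\cdot)_r$ for the mean over $D_r^a$.

\begin{definition}\label{def:regular}
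Let $0<\ell\le1$. A connected open set $\Omega\Subset\M$ is \emph{regular at scale $\ell$} if for every $p\in\overline\Omega$ there are $a\in\overline\Gamma$ and a smooth orientation preserving chart $\Phi_p:B_\ell(0)\to\M$ such that, with $\overline g\coloneqq\Phi_p^*g$,
\[
\Phi_p(0)=p,\qquad\Phi_p^{-1}(\Omega)=D_\ell^a,\qquad\overline g(0)=\Id,\qquad|D\overline g|\le\frac1{2\ell}.
\]
The set where $\partial\Omega$ is not smooth is called the \emph{edge} of $\Omega$.
\end{definition}

The next lemma is the only place where the special form of $\mathbb C$ matters. It is proved in Appendix~\ref{app:edge}.

\begin{lemma}\label{lem:linear}
Let $v\in W^{1,2}(D_r^a;\R^n)$ satisfy $\int_{D_r^a}\mathbb CDv:D\phi\,dx=0$ for all $\phi\in C_c^\infty(B_r;\R^n)$. Then, for $0<\theta\le1$,
\[
\fint_{D_{\theta r}^a}|Dv-(Dv)_{\theta r}|^2\,dx\le C\theta^{3/2}\fint_{D_r^a}|Dv|^2\,dx,
\]
where $C$ depends only on $n$, $\mu$ and $\lambda$.
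\end{lemma}

\subsection{Setup}\label{sec:setup}

Let $S\subset\M$ be a compact connected smooth submanifold of dimension $1\le k<n$, with smooth and possibly empty boundary. Set
\[
\mathcal B\coloneqq\{(x,z):x\in S\setminus\partial S,\ z\in N_xS,\ |z|<1\},\qquad\psi_h(x,z)\coloneqq\exp_x(hz),
\]
and $\Omega_h^*\coloneqq\psi_h(\mathcal B)$. We equip $\mathcal B$ with the measure $dz\,d\vol_S$. The Jacobian of $\psi_h$ is then $h^{n-k}(1+\mathcal O(h))$.

\begin{lemma}\label{lem:charts}
There is $c_0>0$ such that $\Omega_h^*$ is regular at scale $c_0h$ for all small $h$.
\end{lemma}

\begin{proof}
Extend $S$ slightly beyond $\partial S$, and let $d_1$ be the distance from the extension. Let $d_2$ be the signed distance from $\partial S$ within the extension, positive in $S$ and continued as a constant along normal geodesics. Put $d_2=1$ if $\partial S=\emptyset$. Near its closure, $\Omega_h^*$ is given by $d_1<h$ and $d_2>0$.

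Fix $p\in\overline{\Omega_h^*}$. If $d_1(p)\ge h/2$, take $d_1(p)-d_1$ as the first coordinate. If $d_2(p)\le h$, take $(d_2-d_2(p))/|\nabla d_2(p)|$ as the second coordinate. The gradients of these functions are orthonormal at $p$, because $\nabla d_1$ is the unit tangent of the normal geodesics. Choose the remaining coordinates linear in normal coordinates at $p$, so that all gradients are orthonormal at $p$. All Hessians are $\mathcal O(1/h)$ on $B_{h/4}(p)$. For small $c_0$ the inverse function theorem therefore gives a chart on $B_{c_0h}(0)$ with $|D\overline g|\le C/h\le1/(2c_0h)$. If $d_i$ was not used, the corresponding inequality holds throughout the chart, and we take $a_i=c_0h$. To fix the orientation we interchange the first two coordinates if necessary.
\end{proof}

The normal connection identifies $T_{(x,z)}\mathcal B$ with $T_xS\oplus N_xS=T_x\M$. For $U:\mathcal B\to\R^s$ we write $dU=\nabla^\parallel U+\nabla^\perp U$, where the first term vanishes on $N_xS$ and the second on $T_xS$. We put $d_hU\coloneqq\nabla^\parallel U+h^{-1}\nabla^\perp U$. For $X\in T_xS$ let $\II_zX$ be the tangential part of $\nabla_X\tilde z$, where $\tilde z$ is a normal field extending $z$. Let $\II_z=0$ on $N_xS$. This is a symmetric endomorphism of $T_x\M$ which is linear in $z$.

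Let $U=u\circ\psi_h$, and let $F(x,z):T_x\M\to T_U\N$ be parallel transport along the normal geodesic followed by $du$. The Jacobi equation gives
\begin{equation}\label{eq:jacobi}
d_hU=F\,\big(\Id+h\,\II_z+\mathcal O(h^2)\big).
\end{equation}

Let $\mathcal Y$ be the set of pairs $(y,R)$ such that $y\in W^{1,2}(S;\N)$, $R$ is a $W^{1,2}$ section of $\mathrm{Hom}(T\M|_S,\R^s)$, and, for almost every $x$, the map $R(x)$ is an orientation preserving isometry onto $T_{y(x)}\N$ with $R|_{T_xS}=dy$. The bending energy of such a pair is
\begin{equation}\label{eq:I}
\mathcal I(y,R)\coloneqq\inf_{\beta\in C^\infty(\overline{\mathcal B};\R^s)}\fint_{\mathcal B}Q\big(R^T\nabla^\parallel(Rz)-\II_z+R^T\nabla^\perp\beta\big).
\end{equation}

It remains to specify the potential in \eqref{eq:Jh}. If $\N$ is closed, $V_h=V_0$ is any fixed smooth function on $\M\times\N$. If $\N=\R^n$, we fix a smooth $f:\M\to\R^n$ and take the balanced dead load
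\[
V_h(p,y)=-\Big(f(p)-\fint_{\Omega_h^*}f\Big)\cdot y,\qquad V_0(x,y)=-\Big(f(x)-\fint_Sf\Big)\cdot y.
\]
In this case the functionals are invariant under translations, and in all compactness statements deformations are normalized to have mean zero. Finally we set
\[
\mathcal I_V(y,R)\coloneqq\mathcal I(y,R)+\fint_SV_0(x,y(x))\,d\vol_S.
\]

\section{Main theorem}

\begin{theorem}\label{thm:main}
Let $k\in\{1,2\}$, let $W$ satisfy (W1)--(W3), and assume \eqref{eq:bending}. Then there is $h_0>0$ such that the following statements hold for $0<h<h_0$.
\begin{enumerate}[(i)]
\item Existence: $J_h$ has a finite minimum on $W^{1,2}(\Omega_h^*;\N)$. Every minimizing sequence has a subsequence which converges strongly in $W^{1,2}$ to a minimizer.
\item Regularity: Every minimizer $u$ is an orientation preserving immersion of class $C^{1,1/2}$ on $\overline{\Omega_h^*}$. Away from the edge it is $C^\infty$ up to the boundary and satisfies
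\[
\Div DW(du)=h^2\nabla_yV_h(p,u)\ \text{ in }\Omega_h^*,\qquad DW(du)\,\nu=0\ \text{ on }\partial\Omega_h^*,
\]
where $\Div$ is the covariant divergence and $\nu$ is the outer normal.
\item Convergence: If $u_h$ are minimizers, then as $h\to0$
\[
\|\dist(du_h,SO(g,\tilde g))\|_{L^\infty}\to0,\qquad h^{-2}J_h(u_h)\to\min_{\mathcal Y}\mathcal I_V.
\]
Every sequence $h\to0$ has a subsequence along which $u_h\circ\psi_h\to y$ uniformly, for some minimizer $(y,R)$ of $\mathcal I_V$.
\item Injectivity: If $y$ is injective for every minimizer $(y,R)$ of $\mathcal I_V$, then every minimizer of $J_h$ is an embedding of $\overline{\Omega_h^*}$.
\end{enumerate}
\end{theorem}

By Proposition~\ref{prop:gamma} below, \eqref{eq:bending} is equivalent to $\mathcal Y\ne\emptyset$. For $k=1$ this always holds. One takes for $y$ a smooth unit speed curve, closed if $S$ is closed, and notes that oriented bundles over a curve are trivial. For $k=2$ and $n=3$ the map $R$ is determined by $y$ and $dy$, so $\mathcal Y$ is the set of $W^{2,2}$ isometric immersions.

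For the geodesic tubes of \cite{KM} we obtain the following.

\begin{corollary}\label{cor:tubes}
Let $S$ be an embedded geodesic segment. For small $h$ the infimum of $E_h$ is attained, and all minimizers have the properties (ii) and (iii). If the length of $S$ is less than the injectivity radius of $\N$, they are embeddings.
\end{corollary}

\begin{proof}
Only the last statement needs an argument. We have $\II=0$, and a geodesic $y$ with parallel $R$ has $\mathcal I=0$. The tangential diagonal entry of the matrix in \eqref{eq:I} is $-y''\cdot Rz$, independently of $\beta$. Since also $y''\cdot y'=0$, the condition $\mathcal I(y,R)=0$ forces $y''\perp T_y\N$. So every minimizer $y$ is a geodesic, which is injective by assumption.
\end{proof}

\begin{remark}\label{rem:sharp}
A tube which is not parallelizable has no $C^1$ immersion into $\R^n$. This gives two counterexamples.

For $S=\mathbb{CP}^1\subset\mathbb{CP}^2$ we have $w_2(T\M|_S)\neq0$. So \eqref{eq:bending} cannot be omitted for $k=2$.

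Next let $S$ be the round sphere $S^4$, viewed as the zero section of an oriented rank $4$ bundle $\M$ with $p_1\ne0$. The tube is again not parallelizable. Away from one point the normal bundle has an oriented orthonormal frame, which can be chosen homogeneous of degree zero near that point. Such a frame is of class $W^{1,2}$. Together with the standard embedding $S^4\subset\R^8$ it defines an element of $\mathcal Y$. So for $k=4$ condition \eqref{eq:bending} does not imply (ii).
\end{remark}

We now state the criterion behind Theorem~\ref{thm:main}. Let $\Omega$ be regular at scale $\ell$, and let $V:\overline\Omega\times\N\to\R$ be smooth with
\begin{equation}\label{eq:V}
|V(p,y)-V(p,y')|\le\ell^{-1}|y-y'|.
\end{equation}
If $\N=\R^n$ we require $V(p,y)=-f(p)\cdot y$ with $\int_\Omega f=0$. Put
\[
J(u)\coloneqq\int_\Omega W(du)+V(p,u)\,d\vol_g,\qquad u\in W^{1,2}(\Omega;\N).
\]

\begin{theorem}\label{thm:criterion}
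There are $\eps_0>0$ and $C$, depending only on $W$ and $\N$, with the following property. Let $0<\eps\le\eps_0$. Suppose that for some $\Delta>0$ every $u$ with $\uJ(u)\le\inf\uJ+\Delta$ satisfies
\begin{equation}\label{eq:small}
\int_{\Omega\cap B_{2\ell}(p)}\dist^2(du,SO(g,\tilde g))\,d\vol_g\le\eps\,\ell^n\qquad\text{for all }p\in\overline\Omega.
\end{equation}
Then $\inf J=\inf\uJ$, and every minimizing sequence of $J$ has a subsequence which converges strongly in $W^{1,2}$ to a minimizer. Every minimizer $u$ belongs to $C^{1,1/2}(\overline\Omega)$ and satisfies
\begin{equation}\label{eq:sup}
\dist^2(du,SO(g,\tilde g))\le C\eps^{1/(n+1)}<\delta_0^2\qquad\text{on }\overline\Omega.
\end{equation}
Away from the edge, $u$ is smooth up to the boundary and solves the Euler--Lagrange equations of $J$ with the natural boundary condition.
\end{theorem}

\begin{remark}
For $V=0$, condition \eqref{eq:small} holds as soon as a single map satisfies $\int_\Omega\dist^2(du,SO(g,\tilde g))\le c\,\eps\ell^n$, where $c>0$ depends only on $W$. Hence Theorem~\ref{thm:criterion} also applies to thick bodies whose incompatibility is small in the sense of energy, and to the small balls of \cite{MS,KMballs}.
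\end{remark}

\section{Decay of the excess}

In this section we work in a chart $\Phi_p$ from Definition~\ref{def:regular}. Thus $|\overline g(x)-\Id|\le|x|/(2\ell)$. For $F:\R^n\to T_y\N$ put
\[
\mathcal W(x,y,F)\coloneqq\uW\big(F\,\overline g^{-1/2}(x)\big)\sqrt{\det\overline g(x)}.
\]
For $r\le\ell$ and $u\in W^{1,2}(D_r^a;\N)$ we define
\begin{gather*}
\uJ(u;r)\coloneqq\int_{D_r^a}\mathcal W(x,u,Du)+V(x,u)\sqrt{\det\overline g}\,dx,\\
e(r)\coloneqq\fint_{D_r^a}\dist^2(Du,SO_u)\,dx,\qquad X(r)\coloneqq\fint_{D_r^a}|Du-(Du)_r|^2\,dx.
\end{gather*}
By Lemma~\ref{lem:rigidity},
\begin{equation}\label{eq:Xe}
X(r)\le C(e(r)+r^2).
\end{equation}

\begin{proposition}\label{prop:decay}
There are $\theta\in(0,\frac14)$, $\eps_1\in(0,1)$ and $C$, depending only on $W$ and $\N$, such that the following holds. Let $\eta\geq 0$. Suppose that $e(r)\le\eps_1$, and that
\begin{equation}\label{eq:almostmin}
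\uJ(u;r)\le\uJ(w;r)+\eta r^n
\end{equation}
for every $w\in W^{1,2}(D_r^a;\N)$ which agrees with $u$ outside a compact subset of $B_r$. Then
\[
X(\theta r)\le\frac\theta2X(r)+C\Big(\frac r\ell+\eta\Big).
\]
\end{proposition}

\begin{proof}
The number $\theta$ is fixed in the last step. Suppose that for every $j\geq 2$ the assertion fails with $\eps_1=1/j$ and $C=j$. The data $u,r,\ell,\eta,a,\overline g,V$ of the counterexamples depend on $j$, but we often omit this index. Put $\tau^2\coloneqq X(r)$. Since $X(\theta r)\le C\theta^{-n}X(r)$, we have $\tau>0$ and
\begin{equation}\label{eq:contra}
r\le\frac r\ell=o(\tau^2),\qquad\eta=o(\tau^2),\qquad X(\theta r)>\frac\theta2\tau^2.
\end{equation}
Together with \eqref{eq:Xe} this gives $r\to0$ and $\tau\to0$.

\medskip
\textbf{Step 1} (Rescaling).
Take $y$ and $R$ from Lemma~\ref{lem:rigidity}. After an isometry of $\R^s$, which does not affect any constant, we may assume that $y=0$, $T_0\N=\R^n\times\{0\}$, $SO_0=SO(n)$ and $R=\Id$. Write $P=P_0$. By \eqref{eq:O},
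\begin{equation}\label{eq:normal}
|F-PF|\le C\min(|y'|,1)\,|F|\qquad\text{for }F:\R^n\to T_{y'}\N.
\end{equation}
Hence the $n\times n$ matrix $A\coloneqq P(Du)_r$ satisfies $|A-(Du)_r|\le Cr$ and $A\to\Id$.

Along a subsequence, $\min(a_i/r,1)\to b_i\in[0,1]$ for $i=1,2$. Set $b=(b_1,b_2,0,\dots,0)$, $D_\rho\coloneqq D_\rho^b$ and $I\coloneqq\{i\in\{1,2\}:b_i<1\}$. Fix $\frac34<\rho_0<\rho_1<1$ with $\rho_0>b_i$ for $i\in I$. Let $\xi\coloneqq\sum_{i\in I}(b_i-a_i/r)e_i$, so that $\xi\to0$. For large $j$, the preimage of $D_r^a$ under $x\mapsto r(x+\xi)$ meets $B_{\rho_1}$ exactly in $D_{\rho_1}$. On this fixed set we write
\[
U_j(x)\coloneqq u(r(x+\xi))=\Lambda_j(x)+r\tau\,v_j(x),
\]
where $\Lambda_j$ is affine with gradient $rA$ and $v_j$ has mean zero. Then
\[
\limsup_j\|Dv_j\|_{L^2(D_{\rho_1})}\le C(n),\qquad\|U_j\|_{L^2(D_{\rho_1})}\le Cr,\qquad\sup_{B_1}|\Lambda_j|\le Cr.
\]
We may assume that $v_j\rightharpoonup v$ in $W^{1,2}(D_{\rho_1};\R^s)$.

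Put $\Sigma\coloneqq D\uW(A)\in\R^{n\times n}\subset\R^{s\times n}$. With a map $w:D_{\rho_1}\to\N$ we associate the functions
\begin{gather*}
G[w]\coloneqq\frac{r^{-1}Dw-A}\tau,\qquad\kappa[w]\coloneqq\frac r\ell+\min(|w|,1),\\
L[w]\coloneqq\frac1{\tau^2}\Big(\mathcal W\big(r(x+\xi),w,r^{-1}Dw\big)-\uW(A)-\tau\,\Sigma:G[w]\Big).
\end{gather*}
Note that $G[U_j]=Dv_j$. We claim the pointwise bounds
\begin{gather}
\big|L-\tau^{-2}\uW(\Id+\tau PG)\big|+|G-PG|^2\le C\big(|A-\Id|+\kappa\big)|G|^2+C\tau^{-2}\kappa,\label{eq:La}\\
L\ge c|G|^2-C\tau^{-2}.\label{eq:Lb}
\end{gather}
Indeed, let $F=A+\tau G$. From \eqref{eq:O}, \eqref{eq:growth} and \eqref{eq:normal} we get
\[
|\mathcal W(r(x+\xi),w,F)-\uW(PF)|+|F-PF|^2\le C\kappa(1+|F|^2).
\]
Moreover, for all $H\in\R^{n\times n}$,
\[
|\uW(A+H)-\uW(A)-\Sigma:H-\uW(\Id+H)|\le C|A-\Id|\,|H|^2.
\]
This follows from Taylor's formula if $|H|\le\delta_0/2$, and from \eqref{eq:growth} and $|\Sigma|\le C|A-\Id|$ otherwise. With $H=\tau PG$ we obtain \eqref{eq:La}. The bound \eqref{eq:Lb} follows from $\mathcal W\ge c|F|^2-C$.

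\medskip
\textbf{Step 2} (Lower bound).
By \eqref{eq:contra} we have $\int\kappa[U_j]=o(\tau^2)$. So there are $\beta_j\to0$ such that the set $Z_j\coloneqq\{\kappa[U_j]>\beta_j\}$ has measure $o(\tau^2)$. For $w=U_j$, the integral of the left hand side of \eqref{eq:La} over $D_{\rho_1}\setminus Z_j$ tends to zero. Let $\chi_j$ be the characteristic function of
\[
\{x\notin Z_j:|Dv_j(x)|+|Dv(x)|\le\tau^{-1/4}\}.
\]
Then $\chi_j\to1$ in measure, and hence $\chi_jDv_j\rightharpoonup Dv$ in $L^2$. We also have
\begin{equation}\label{eq:normalsmall}
\chi_j(Dv_j-PDv_j)\to0\quad\text{in }L^2.
\end{equation}
Thus $v$ takes values in $\R^n$.

Put $d_j\coloneqq\tau^{-1}\dist(\Id+\tau Dv_j,SO(n))$, with the distance taken in $\R^{s\times n}$. We distinguish three regions. Where $\chi_j=1$, we have $\tau^{-2}\uW(\Id+\tau PDv_j)=Q(PDv_j)+\mathcal O(\tau^{1/4})$. On $Z_j$ we use \eqref{eq:Lb} and $d_j\le|Dv_j|$. On the remaining set we use
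\[
d_j^2\le C\tau^{-2}\uW(\Id+\tau PDv_j)+|Dv_j-PDv_j|^2.
\]
It follows that, for every $\rho\le\rho_1$,
\begin{equation}\label{eq:lower}
\int_{D_\rho}L[U_j]\,dx\ge\int_{D_\rho}Q(\chi_jPDv_j)\,dx+c\int_{D_\rho}(1-\chi_j)\,d_j^2\,dx-o(1).
\end{equation}

\medskip
\textbf{Step 3} (Competitors).
Extend $v_j$ and $v$ to $B_{\rho_1}$ by even reflection in the hyperplanes $x_i=-b_i$, $i\in I$. This is possible because reflecting a point with $x_i<-b_i$ does not increase its norm. By Fatou's lemma and the compactness of the trace, there are $\rho\in(\rho_0,\rho_1)$ and a subsequence such that $v_j$ is bounded in $W^{1,2}(\partial B_\rho)$ and converges to $v$ in $L^2(\partial B_\rho)$.

Let $\phi\in C_c^\infty(B_{\rho_0};\R^n)$, and let $v_j'$ be the composition of $v+\phi$ with the radial retraction onto $\overline B_{1/\tau}$. Then $v_j'\to v+\phi$ in $W^{1,2}(B_\rho)$. Both $v_j$ and $v_j'$ take values in
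\[
K_j\coloneqq\{\zeta\in\R^s:\dist(r\tau\zeta,\N)\le Cr\}.
\]
Let $\tilde v_j$ be given by Lemma~\ref{lem:luckhaus} on the annulus, and by $v_j'(x/(1-\gamma_j))$ on the inner ball. Then $\tilde v_j=v_j$ on $\partial B_\rho$ and $\tilde v_j\to v+\phi$ strongly in $W^{1,2}(B_\rho)$. The maps $Y_j\coloneqq\Lambda_j+r\tau\tilde v_j$ satisfy $\dist(Y_j,\N)\le Cr$ and $\|Y_j\|_{L^2}\le Cr$. We may therefore define $w_j\coloneqq\pi(Y_j)$ in $D_\rho$ and $w_j\coloneqq U_j$ elsewhere. Since $|D\pi(Y_j)-P|\le C\min(|Y_j|,1)$ and $r/\tau\to0$,
\[
G[w_j]=\frac{(D\pi(Y_j)-P)A}\tau+D\pi(Y_j)D\tilde v_j\to Dv+D\phi\quad\text{strongly in }L^2(D_\rho).
\]
Also $\|w_j\|_{L^2}\le Cr$, so $\int\kappa[w_j]=o(\tau^2)$. By \eqref{eq:La}, \eqref{eq:growth} and dominated convergence,
\[
\int_{D_\rho}L[w_j]\,dx\to\int_{D_\rho}Q(Dv+D\phi)\,dx.
\]

Now use $w_j$, in the original variables, in \eqref{eq:almostmin} and divide by $r^n\tau^2$. By \eqref{eq:V} the potential contributes at most $C\tau^{-2}r/\ell=o(1)$. The matrix $G[w_j]-Dv_j$ is the gradient of a map which vanishes outside $B_\rho$. Its $i$-th column therefore has integral zero unless $i\in I$. With $t_j^i\coloneqq\tau^{-1}\Sigma e_i\in\R^n$ we arrive at
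\begin{equation}\label{eq:upper}
\int_{D_\rho}L[U_j]\,dx\le\int_{D_\rho}Q(Dv+D\phi)\,dx+\sum_{i\in I}t_j^i\cdot\Big(\int_{D_\rho}\partial_i\phi\,dx+o(1)\Big)+o(1).
\end{equation}

\medskip
\textbf{Step 4} (The limit problem).
The vector $\int_{D_\rho}\partial_i\phi$ is minus the integral of $\phi$ over the face $x_i=-b_i$. For $i\in I$ these vectors can be prescribed independently. The left hand side of \eqref{eq:upper} is bounded below by \eqref{eq:lower}. If $t_j=(t_j^i)_{i\in I}$ were unbounded, division by $|t_j|$ would give a unit vector $\hat t$ with $\sum_i\hat t^i\cdot\int\partial_i\phi\ge0$ for all $\phi$, which is impossible. So we may assume $t_j^i\to t^i$. By \eqref{eq:lower}, \eqref{eq:upper} and weak lower semicontinuity,
\[
\int_{D_\rho}Q(Dv)\,dx\le\int_{D_\rho}Q(Dv+D\phi)\,dx+\sum_{i\in I}t^i\cdot\int_{D_\rho}\partial_i\phi\,dx.
\]
Hence
\begin{equation}\label{eq:limitEL}
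\int_{D_\rho}\mathbb CDv:D\phi+\sum_{i\in I}t^i\cdot\partial_i\phi\,dx=0\qquad\text{for all }\phi\in C_c^\infty(B_{\rho_0};\R^n).
\end{equation}

Let $I'\coloneqq\{i\in I:b_i<\frac12\}$. For $i\in I'$ we test \eqref{eq:limitEL} with functions supported in $B_{3/4}\cap\{x_{3-i}>0\}$ and get $|t^i|\le C(n,\mu,\lambda)$. By frame indifference, $\Sigma A^T$ and hence $A^{-1}\Sigma$ is symmetric. If $I'=\{1,2\}$, this gives $e_2\cdot A^{-1}t_j^1=e_1\cdot A^{-1}t_j^2$, and in the limit $t^1\cdot e_2=t^2\cdot e_1$. In all cases there is thus a symmetric matrix $B$ with $\mathbb CB\,e_i=t^i$ for $i\in I'$ and $|B|\le C(n,\mu,\lambda)$. The map $v+Bx$ satisfies the assumption of Lemma~\ref{lem:linear} in $D_{1/2}$. Therefore
\begin{equation}\label{eq:vdecay}
\min_{H\in\R^{n\times n}}\fint_{D_{2\theta}}|Dv-H|^2\,dx\le C(n,\mu,\lambda)\,\theta^{3/2}.
\end{equation}

\medskip
\textbf{Step 5} (Strong convergence).
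Take $\phi=0$ in \eqref{eq:upper} and compare with \eqref{eq:lower}. This gives
\[
\sym(\chi_jPDv_j)\to\sym Dv,\qquad(1-\chi_j)\,d_j\to0\qquad\text{in }L^2(D_\rho).
\]
Consider the function $\tau^{-1}\dist(\Id+\tau(Dv_j-Dv),SO(n))$. Where $\chi_j=0$, it is at most $d_j+|Dv|$. Where $\chi_j=1$, it is at most
\[
|\sym(PDv_j-Dv)|+|Dv_j-PDv_j|+C\tau^{1/2}.
\]
In view of \eqref{eq:normalsmall} it tends to zero in $L^2(D_\rho)$. We apply \eqref{eq:FJM} to $x+\tau(v_j-v)$ and find that the distance of $Dv_j-Dv$ from the constants tends to zero in $L^2(D_\rho)$. Since $Dv_j\rightharpoonup Dv$, the convergence is strong.

For large $j$ the preimage of $D_{\theta r}^a$ lies in $D_{2\theta}$ and has comparable volume. So \eqref{eq:vdecay} yields $\limsup\tau^{-2}X(\theta r)\le C_2\theta^{3/2}$ with $C_2=C_2(n,\mu,\lambda)$. If $\theta$ is chosen with $C_2\theta^{1/2}<\frac12$, this contradicts \eqref{eq:contra}.
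\end{proof}

\section{Existence and regularity of minimizers}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Let $u_j$ be any minimizing sequence for $\uJ$. It is bounded in $W^{1,2}$, by (W3) and the Poincar\'e inequality. Along a subsequence, $u_j\rightharpoonup u$ and the measures $|du_j-du|^2\,d\vol_g$ converge weakly$^*$ to a measure $\mathfrak m$ on $\overline\Omega$.

\medskip
\textbf{Step 1} (Iteration).
Fix $p\in\overline\Omega$ and work in the chart $\Phi_p$. Let $\overline e(r)$ and $\overline X(r)$ be the upper limits, as $j\to\infty$, of the quantities $e(r)$ and $X(r)$ for $u_j$. For fixed $r$, the maps $u_j$ satisfy \eqref{eq:almostmin} with $\eta=r^{-n}(\uJ(u_j)-\inf\uJ)$, which tends to zero. We claim that $\overline e(r)<\eps_1$ implies
\begin{equation}\label{eq:iteration}
\overline X(\theta r)\le\frac\theta2\overline X(r)+C\frac r\ell,\qquad
\overline e(\theta r)^{1/2}\le\overline e(r)^{1/2}+C\overline X(r)^{1/2}+Cr.
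\end{equation}
The first inequality is Proposition~\ref{prop:decay}. For the second, take $y$ from Lemma~\ref{lem:rigidity} applied to $u_j$ on $D_r^a$. The function $\dist(Du_j,SO_{u_j})$ differs from the constant $\dist((Du_j)_r,SO_y)$ by at most $|Du_j-(Du_j)_r|+C|u_j-y|$. So both $e(r)^{1/2}$ and $e(\theta r)^{1/2}$ are within $C(X(r)^{1/2}+r)$ of that constant.

Put $\delta\coloneqq\eps^{1/(n+1)}$ and $r_i\coloneqq\theta^i\delta\ell$. Since $|\overline g-\Id|\le\delta$ on $B_{r_0}$, assumption \eqref{eq:small} gives $\overline e(r_0)\le C(\eps\delta^{-n}+\delta^2)\le C\delta$. By \eqref{eq:Xe} also $\overline X(r_0)\le C\delta$. If $\overline e(r_m)<\eps_1$ for all $m<i$, then \eqref{eq:iteration} and summation of geometric series yield
\begin{equation}\label{eq:allscales}
\overline X(r_i)\le C\delta\theta^i=C\frac{r_i}\ell,\qquad\overline e(r_i)\le C\delta,
\end{equation}
with $C$ independent of $i$. For small $\eps_0$ we have $C\delta<\eps_1$. So \eqref{eq:allscales} holds for all $i$, by induction. It follows that $\overline X(r)\le Cr/\ell$ and $\overline e(r)\le C\delta$ for all $r\le r_0$.

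\medskip
\textbf{Step 2} (Compactness and H\"older continuity).
By weak convergence,
\[
\limsup_{j\to\infty}\fint_{D_r^a}|Du_j-Du|^2\,dx+\fint_{D_r^a}|Du-(Du)_r|^2\,dx=\overline X(r)\le C\frac r\ell.
\]
The first term shows that $\mathfrak m(B_{r/2}(p))\le Cr^{n+1}/\ell$ for all $p\in\overline\Omega$. Since $\overline\Omega$ is covered by $\mathcal O(r^{-n})$ such balls, $\mathfrak m=0$. Thus $u_j\to u$ strongly in $W^{1,2}$, and by \eqref{eq:growth} the map $u$ minimizes $\uJ$.

The transition maps between the charts $\Phi_p$ are isometries between metrics with bounded Christoffel symbols. Their first and second derivatives are therefore bounded independently of $p$. Hence the bound on the second term implies Campanato's condition in every fixed chart, and $u\in C^{1,1/2}(\overline\Omega)$. Letting $r\to0$ in $\overline e(r)\le C\delta$ we obtain \eqref{eq:sup}, after reducing $\eps_0$.

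\medskip
\textbf{Step 3} (Return to $W$).
By \eqref{eq:sup} and \eqref{eq:minorant}, every $w\in W^{1,2}(\Omega;\N)$ satisfies
\[
J(u)=\uJ(u)\le\uJ(w)\le J(w).
\]
So $u$ minimizes $J$, and $\inf J=\inf\uJ$. Consequently every minimizing sequence for $J$ is a minimizing sequence for $\uJ$, and Steps 1 and 2 apply to it. In particular they apply to the constant sequence formed by a minimizer of $J$.

For a minimizer $u$, the derivative $du$ stays in a compact subset of the region where $W$ is smooth. We can therefore differentiate $J(\pi(u+t\phi))$ at $t=0$ for every $\phi\in C^1(\overline\Omega;\R^s)$, and we obtain the weak Euler--Lagrange equations. In local coordinates they form a quasilinear system in divergence form, with smooth coefficients and natural boundary condition. In suitable orthonormal bases at $p$ and $u(p)$, the principal part of its linearization differs from $\mathbb C$ by $\mathcal O(\delta^{1/2})$. For small $\eps_0$ it is coercive on balls and half balls, by Korn's inequality. Since $u\in C^{1,1/2}$, difference quotients and the Schauder estimates \cite{ADN} show that $u$ is smooth in $\Omega$ and up to the smooth part of $\partial\Omega$.
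\end{proof}

\section{Convergence of the energy and proof of the main theorem}

We return to the setting of Section~\ref{sec:setup}, at first with arbitrary $k$. Cover $S$ by finitely many closed coordinate cubes whose interiors relative to $S$ still cover $S$. On each of them choose an orthonormal frame $\nu_j$ of the normal bundle such that the Fermi coordinates $\psi(x,z)=\exp_x\sum_jz_j\nu_j(x)$ preserve the orientation. For $u:\Omega_h^*\to\N$ write $\overline u=u\circ\psi$ and $U=u\circ\psi_h$. Then
\begin{equation}\label{eq:coords}
d_hU(x,z)=D\overline u(x,hz)\,(\Id+\mathcal O(h)).
\end{equation}

\begin{lemma}\label{lem:thin}
Let $q$ be a cube of side $d\ge h$ contained in one of the coordinate cubes. Then
\[
\min_{A\in\R^{s\times n}}\int_{q\times B_h}|D\overline u-A|^2\le C\,\frac{d^2}{h^2}\int_{q\times B_h}\Big(\dist^2(du,SO(g,\tilde g))\circ\psi+h^2\Big).
\]
\end{lemma}

\begin{proof}
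Divide $q$ into $m^k$ congruent cubes, where $m=\lceil d/h\rceil$, and call their products with $B_h$ cells. On a cell, or on the union of two cells with a common face, the metric is constant up to $\mathcal O(h)$. After a linear change of variables, Lemma~\ref{lem:rigidity} gives the asserted estimate on these sets, without the factor $d^2/h^2$. This controls the differences between the means of $D\overline u$ over neighboring cells. We conclude by the discrete Poincar\'e inequality on $\{1,\dots,m\}^k$, whose constant is $Cm^2$.
\end{proof}

\begin{proposition}\label{prop:gamma}
Let $h\to0$ along a sequence.
\begin{enumerate}[(i)]
\item Compactness and lower bound: Suppose that $E_h(u_h)\le Ch^2$. Then there are a subsequence and $(y,R)\in\mathcal Y$ such that $u_h\circ\psi_h\to y$ in $L^2$ and
\[
\liminf_{h\to0}\frac1{h^2\vol(\Omega_h^*)}\int_{\Omega_h^*\setminus Z_h}\uW(du_h)\,d\vol_g\ge\mathcal I(y,R)
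\]
for all measurable sets $Z_h$ with $\vol(Z_h)/\vol(\Omega_h^*)\to0$.
\item Recovery sequence: For $(y,R)\in\mathcal Y$ there are $u_h\in W^{1,2}(\Omega_h^*;\N)$ such that $u_h\circ\psi_h\to y$ in $L^2$ and
\[
\limsup_{h\to0}\frac1{h^2}\fint_{\Omega_h^*}\uW(du_h)\,d\vol_g\le\mathcal I(y,R).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Let $U_h=u_h\circ\psi_h$, and let $F_h$ be as in \eqref{eq:jacobi}. Denote by $y_h(x)$ and $R_h(x)$ the means of $U_h$ and $d_hU_h$ over the fibre at $x$. The maps $U_h$ are bounded in $W^{1,2}(\mathcal B)$ and $\nabla^\perp U_h\to0$. So along a subsequence $U_h\to y$ in $L^2$, with $y\in W^{1,2}(S;\N)$.

We apply Lemma~\ref{lem:thin} and \eqref{eq:coords} to families of cubes of side $d$ with bounded overlap. For $d$ comparable to $h$ we find that
\[
H_h\coloneqq\frac{d_hU_h-R_h}h\quad\text{is bounded in }L^2(\mathcal B).
\]
For fixed $d$ we find $\sum_q\min_A\int_q|R_h-A|^2\le Cd^2$. So $R_h$ is within $Cd$ of a piecewise constant function on a fixed grid, and a subsequence converges in $L^2$ to some $R$. The same bound holds for $R$. It implies $\|R(\cdot+\xi)-R\|_{L^2}\le C|\xi|$ on the common domain of the two functions, and hence $R\in W^{1,2}$. Normal parallel transport preserves the measure on the fibres, so $dy_h=R_h|_{TS}$ and $dy=R|_{TS}$. Since $(U_h,F_h)\to(y,R)$ in $L^2$ and $E_h(u_h)\to0$, we get $(y,R)\in\mathcal Y$.

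Put $\zeta_h\coloneqq(U_h-y_h)/h$ and $\beta_h\coloneqq(\zeta_h-R_hz)/h$. Then $H_h=\nabla^\parallel\zeta_h+\nabla^\perp\beta_h$. By the Poincar\'e inequality on the fibres, $\beta_h$ is bounded in $L^2$. Hence $\zeta_h\to Rz$ in $L^2$ and, along a subsequence, $\beta_h\rightharpoonup\beta$ with $\nabla^\perp\beta\in L^2$. By \eqref{eq:jacobi},
\[
G_h\coloneqq\frac{F_h-R_h}h\rightharpoonup G\coloneqq\nabla^\parallel(Rz)+\nabla^\perp\beta-R\,\II_z\qquad\text{in }L^2.
\]
Like $H_h$ and $\II_z$, the limit $G$ has mean zero on almost every fibre.

The rescaled strain $\Xi_h\coloneqq h^{-1}\big((F_h^TF_h)^{1/2}-\Id\big)$ is bounded in $L^2$. We may assume $\Xi_h\rightharpoonup\Xi$. Computing $(F_h^TF_h-\Id)/(2h)$ in two ways gives
\[
\Xi_h+\frac h2\Xi_h^2=\frac{R_h^TR_h-\Id}{2h}+\sym(R_h^TG_h)+\frac h2G_h^TG_h.
\]
The first term on the right does not depend on $z$. So $\Xi-\sym(R^TG)$ does not depend on $z$, and
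\[
\fint_{\mathcal B}Q(\Xi)\ge\fint_{\mathcal B}Q(R^TG)\ge\mathcal I(y,R).
\]
In the last step we approximated $\beta$ by smooth maps, with convergence of $\nabla^\perp\beta$ in $L^2$.

Let $\chi_h$ be the characteristic function of $\{|\Xi_h|\le h^{-1/2}\}\setminus\psi_h^{-1}(Z_h)$. Where $\chi_h=1$ we have
\[
h^{-2}\uW(F_h)\ge Q(\Xi_h)-Ch^{1/2}|\Xi_h|^2.
\]
Indeed, if $F_h$ preserves the orientation then $\uW(F_h)=\uW(\Id+h\Xi_h)$, and otherwise $\uW(F_h)\ge c_W$. Since $\chi_h\to1$ in measure, $\chi_h\Xi_h\rightharpoonup\Xi$ in $L^2$. The assertion follows by weak lower semicontinuity.

\medskip
(ii) Let $\beta$ be smooth and define $u_h$ by $U_h\coloneqq\pi(y+hRz+h^2\beta)$. Then
\[
d_hU_h=D\pi(y+hRz+h^2\beta)\big(R+h\nabla^\parallel(Rz)+h\nabla^\perp\beta+h^2\nabla^\parallel\beta\big).
\]
Since $R$ is bounded, \eqref{eq:jacobi} shows that $G_h\coloneqq(F_h-R)/h$ converges, in $L^2$ and almost everywhere, to
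\[
G\coloneqq D^2\pi(y)(Rz,R\,\cdot)+P_y\big(\nabla^\parallel(Rz)+\nabla^\perp\beta\big)-R\,\II_z.
\]
Differentiating $\pi\circ\pi=\pi$ twice, we see that $D^2\pi(y)$ maps pairs of tangent vectors to normal vectors. Hence $R^TG$ is the matrix in \eqref{eq:I}. By \eqref{eq:O}, the distance of $F_h$ from the orientation preserving isometries onto $T_{U_h}\N$ is at most $h(C+|G_h|)$. Thus $h^{-2}\uW(F_h)\le C(1+|G_h|^2)$, and $h^{-2}\uW(F_h)\to Q(R^TG)$ almost everywhere. We conclude by dominated convergence and a diagonal argument in $\beta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Call $u$ \emph{almost minimal} if $\uJ_h(u)\le\inf\uJ_h+h^3$.

\medskip
\textbf{Step 1} (The energy does not concentrate).
Every $u$ satisfies $|\fint V_h(p,u)|\le C(1+E_h(u))$. This is trivial for closed $\N$, and for $\N=\R^n$ it follows from the Poincar\'e inequality on $\mathcal B$. By \eqref{eq:bending}, \eqref{eq:growth} and (W3), almost minimal maps therefore have $E_h(u)\le Ch^2$ for small $h$.

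Let $u_h$ be almost minimal along a sequence $h\to0$. Take a subsequence and $(y,R)$ as in Proposition~\ref{prop:gamma}(i). The potential term is continuous under $L^2$ convergence of $u_h\circ\psi_h$. Comparison with recovery sequences gives
\[
\mathcal I_V(y,R)\le\liminf h^{-2}\uJ_h(u_h)\le\limsup h^{-2}\uJ_h(u_h)\le\inf_{\mathcal Y}\mathcal I_V.
\]
So $(y,R)$ minimizes $\mathcal I_V$, and $h^{-2}\fint\uW(du_h)\to\mathcal I(y,R)$. We subtract the lower bound of Proposition~\ref{prop:gamma}(i) and obtain
\begin{equation}\label{eq:noconc}
\frac1{h^{n+2-k}}\int_{Z_h}\dist^2(du_h,SO(g,\tilde g))\,d\vol_g\to0\qquad\text{whenever }\frac{\vol(Z_h)}{\vol(\Omega_h^*)}\to0.
\end{equation}
Every subsequence has a further subsequence for which this is true, so \eqref{eq:noconc} holds for the whole sequence.

\medskip
\textbf{Step 2} (Proof of (i)--(iii)).
Let $\ell=c_0h$ be as in Lemma~\ref{lem:charts}. The sets $Z_h=\Omega_h^*\cap B_{2\ell}(p_h)$ have volume fraction $\mathcal O(h^k)$ for any choice of the points $p_h$. Since $k\le2$, we have $h^{n+2-k}\le h^n$. Hence \eqref{eq:noconc} shows that almost minimal maps satisfy \eqref{eq:small} with numbers $\eps=\eps(h)\to0$. The potential $h^2V_h$ satisfies \eqref{eq:V} for small $h$. Theorem~\ref{thm:criterion} now gives (i), (ii) and the first limit in (iii). It also shows that minimizers of $J_h$ minimize $\uJ_h$, with the same value. So Step 1 applies to them and yields the rest of (iii). The convergence is uniform because the maps $u_h\circ\psi_h$ are uniformly Lipschitz.

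\medskip
\textbf{Step 3} (Proof of (iv)).
Suppose that along a sequence $h\to0$ there are minimizers $u_h$ and points $p_h\ne p_h'$ with $u_h(p_h)=u_h(p_h')$. By (iii) and the injectivity of the limit we may assume that $p_h$ and $p_h'$ tend to the same point of $S$. We work in Fermi coordinates near that point and put $d\coloneqq|p_h-p_h'|$, so that $d\to0$. We claim that there are convex sets $C_h$, with $p_h,p_h'\in\overline{C_h}$, and matrices $A_h$ such that
\begin{equation}\label{eq:affine}
\fint_{C_h}|D\overline u_h-A_h|^2\to0.
\end{equation}
If $d\le h$, let $C_h$ be the part of the coordinate tube inside $B_d(p_h)$. It contains a ball of radius $cd$, and \eqref{eq:affine} follows from Lemma~\ref{lem:rigidity} and (iii). If $d>h$, let $C_h=q\times B_h$ for a suitable cube $q$ of side $d$. By Lemma~\ref{lem:thin}, the left hand side of \eqref{eq:affine} can be made at most
\[
\frac{Cd^{2-k}}{h^{n+2-k}}\int_{\psi(C_h)}\dist^2(du_h,SO(g,\tilde g))\,d\vol_g+Cd^2.
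\]
This tends to zero by \eqref{eq:noconc}.

By (iii) the singular values of $D\overline u_h$ are bounded above and away from zero. By \eqref{eq:affine} the same is true for $A_h$. Rescale $C_h$ to unit size, by the factor $1/d$ in the first case, and by $1/d$ in $x$ and $1/h$ in $z$ in the second. The maps $d^{-1}(\overline u_h-A_h\,\cdot)$ are then uniformly Lipschitz, and their gradients tend to zero in $L^2$. By interpolation and Morrey's inequality their oscillation tends to zero. Hence $|A_h(p_h-p_h')|=o(d)$, which is a contradiction.
\end{proof}

\appendix

\section{The traction problem near an edge}\label{app:edge}

Write $\Gamma_r\coloneqq\Gamma\cap B_r(0)$. We call $v$ a \emph{solution} in $\Gamma_r$ if it satisfies the assumption of Lemma~\ref{lem:linear} with $a=0$. The affine solutions are the maps with gradient in
\[
\mathcal A\coloneqq\{B\in\R^{n\times n}:\mathbb CB\,e_1=\mathbb CB\,e_2=0\}.
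\]
Let $\eta$ be a cut-off function. Testing with $\eta^2v$ and applying Korn's inequality to $\eta v$ gives
\begin{equation}\label{eq:cacc}
\int_{\Gamma_{r/2}}|Dv|^2\,dx\le\frac C{r^2}\int_{\Gamma_r}|v|^2\,dx.
\end{equation}
We use the following result of Blum and Rannacher \cite[Thm.~2]{BR}. If $\Theta\in W_0^{2,2}((0,1)^2)$ and $\Delta^2\Theta\in L^2$, then $\Theta\in W^{4,2}$ and
\begin{equation}\label{eq:BR}
\|\Theta\|_{W^{4,2}}\le C\|\Delta^2\Theta\|_{L^2}.
\end{equation}

\begin{lemma}\label{lem:liouville}
Let $v$ be a solution in every $\Gamma_r$, with $\fint_{\Gamma_r}|Dv|^2\le Cr^{3/2}$ for $r\ge1$. Then $v$ is affine.
\end{lemma}

\begin{proof}
Assume first that $\partial_mv$ is constant for all $m\ge3$. Then $Dv$ and $\sigma\coloneqq\mathbb CDv$ are functions on the quadrant $K=(0,\infty)^2$, and
\begin{equation}\label{eq:2d}
\int_K\sigma_{i1}\partial_1\phi+\sigma_{i2}\partial_2\phi=0\qquad\text{for all }\phi\in C_c^\infty(\R^2),\ i=1,\dots,n.
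\end{equation}
For $m\ge3$, the vector $(\sigma_{m1},\sigma_{m2})$ is the gradient of $\mu(v_m+x_1\partial_mv_1+x_2\partial_mv_2)$ with respect to $(x_1,x_2)$. By \eqref{eq:2d}, the even extension of this function is harmonic in $\R^2$. Its gradient grows sublinearly and is therefore constant. So $v_m$ is affine.

Extend $\sigma'\coloneqq(\sigma_{ij})_{i,j\le2}$ by zero to $\R^2$. It is symmetric and, by \eqref{eq:2d}, divergence free. Hence $\sigma'=\operatorname{cof}D^2\Theta$ for a function $\Theta\in W^{2,2}_{\rm loc}(\R^2)$. After subtracting an affine function we have $\Theta=0$ outside $K$. In $K$ we have $0=\Div\Div\sigma=(2\mu+\lambda)\Delta\Div v$. Since $\Delta\Theta=\tr\sigma'$ is an affine function of $\Div v$, it follows that $\Delta^2\Theta=0$ in $K$.

Take $\eta\in C_c^\infty(B_1)$ with $\eta=1$ on $B_{1/2}$. The function $\Delta^2(\eta\Theta)$ is supported away from the corner. By the regularity theory at flat boundaries, its norm in $L^2(K)$ is at most $C\|D^2\Theta\|_{L^2(B_2)}$. From \eqref{eq:BR}, the Sobolev embedding and scaling we get
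\[
[D^2\Theta]_{C^{0,7/8}(K\cap B_{r/2})}\le Cr^{-7/8}\Big(\fint_{B_{2r}}|D^2\Theta|^2\Big)^{1/2}\le Cr^{-1/8}.
\]
Letting $r\to\infty$, we see that $\sigma'$ is constant in $K$. Since $\mu>0$ and $\mu+\lambda>0$, the planar symmetric gradient of $(v_1,v_2)$ is constant. So $v$ is affine.

Now consider the general case. Let $\partial^\alpha$ denote derivatives in $x_3,\dots,x_n$. By difference quotients and \eqref{eq:cacc}, $\partial^\alpha v$ is a solution and
\[
\fint_{\Gamma_r}|D\partial^\alpha v|^2\le C_\alpha r^{3/2-2|\alpha|}\qquad\text{for }r\ge1.
\]
Thus $D\partial^\alpha v=0$ for large $|\alpha|$. Suppose that this holds for all $|\alpha|=l+1$. Then for $|\alpha|=l$ the first part of the proof shows that $D\partial^\alpha v$ is constant. If $l\ge1$, the constant is zero by the last estimate. Descending induction on $l$ completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:linear}]
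By scaling we may assume that $r=1$ and $\fint_{D_1^a}|Dv|^2\le1$.

First let $a=0$, and put $\Psi(t)\coloneqq\min_{B\in\mathcal A}\fint_{\Gamma_t}|Dv-B|^2$. We claim that
\begin{equation}\label{eq:edge}
\Psi(t)\le Ct^{3/2}\qquad\text{for }0<t\le1.
\end{equation}
Otherwise there are solutions $v_j$ and radii $s_j$ with $s_j^{-3/2}\Psi_j(s_j)\to\infty$. Let $t_j$ maximize $t^{-3/2}\Psi_j(t)$ on $[s_j,1]$. Since $\Psi_j(t)\le t^{-n}$, we have $t_j\to0$. We dilate by $1/t_j$, subtract an affine solution and normalize. This gives solutions $\hat v_j$ with mean zero on $\Gamma_1$ and
\[
\fint_{\Gamma_1}|D\hat v_j|^2=\hat\Psi_j(1)=1,\qquad\hat\Psi_j(t)\le t^{3/2}\quad\text{for }1\le t\le1/t_j.
\]
Comparing the optimal matrices at dyadic radii, we get $\fint_{\Gamma_t}|D\hat v_j|^2\le Ct^{3/2}$ in the same range. By Rellich's theorem and \eqref{eq:cacc}, applied to differences, a subsequence converges strongly in every $W^{1,2}(\Gamma_t)$. The limit has $\hat\Psi(1)=1$, but by Lemma~\ref{lem:liouville} it is an affine solution. This contradiction proves \eqref{eq:edge}.

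For general $a$, let $d=|(a_1,a_2)|$ be the distance from the origin to the edge of $\Gamma-a$. If $t\le\min(d/2,1)$, then $B_t$ meets at most one face. The usual estimates in the interior and at a flat boundary, which follow from difference quotients and Korn's inequality, give
\begin{equation}\label{eq:flat}
\sup_{D_{t/2}^a}|D^2v|^2\le\frac C{t^2}\min_{B\in\mathcal A}\fint_{D_t^a}|Dv-B|^2.
\end{equation}
If $d\ge\frac12$, the lemma follows from \eqref{eq:flat} with $t=\frac14$. If $d<\frac12$, we apply \eqref{eq:edge} in the ball of radius $\frac12$ around the nearest point of the edge. We obtain
\[
\min_{B\in\mathcal A}\fint_{D_t^a}|Dv-B|^2\le Ct^{3/2}\qquad\text{for }d/4\le t\le1.
\]
This settles the case $\theta\ge d/4$. For $\theta<d/4$ we insert this bound into \eqref{eq:flat} with $t=d/2$. The mean square oscillation of $Dv$ on $D_\theta^a$ is then at most $C\theta^2d^{-1/2}\le C\theta^{3/2}$.
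\end{proof}

\begin{thebibliography}{99}

\bibitem{AF} E.~Acerbi and N.~Fusco. Local regularity for minimizers of non convex integrals. \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4)}, 16:603--636, 1989.

\bibitem{ADN} S.~Agmon, A.~Douglis, and L.~Nirenberg. Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions II. \emph{Comm. Pure Appl. Math.}, 17:35--92, 1964.

\bibitem{Ball77} J.~M. Ball. Convexity conditions and existence theorems in nonlinear elasticity. \emph{Arch. Rational Mech. Anal.}, 63:337--403, 1977.

\bibitem{Ball02} J.~M. Ball. Some open problems in elasticity. In \emph{Geometry, Mechanics, and Dynamics}, pages 3--59. Springer, 2002.

\bibitem{BR} H.~Blum and R.~Rannacher. On the boundary value problem of the biharmonic operator on domains with angular corners. \emph{Math. Methods Appl. Sci.}, 2:556--581, 1980.

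\bibitem{CDKM} S.~Conti, G.~Dolzmann, B.~Kirchheim, and S.~M\"uller. Sufficient conditions for the validity of the Cauchy--Born rule close to $SO(n)$. \emph{J. Eur. Math. Soc.}, 8:515--530, 2006.

\bibitem{DNP} G.~Dal~Maso, M.~Negri, and D.~Percivale. Linearized elasticity as $\Gamma$-limit of finite elasticity. \emph{Set-Valued Anal.}, 10:165--183, 2002.

\bibitem{EG} L.~C. Evans and R.~F. Gariepy. Blowup, compactness and partial regularity in the calculus of variations. \emph{Indiana Univ. Math. J.}, 36:361--371, 1987.

\bibitem{FJM02} G.~Friesecke, R.~D. James, and S.~M\"uller. A theorem on geometric rigidity and the derivation of nonlinear plate theory from three-dimensional elasticity. \emph{Comm. Pure Appl. Math.}, 55:1461--1506, 2002.

\bibitem{FJM06} G.~Friesecke, R.~D. James, and S.~M\"uller. A hierarchy of plate models derived from nonlinear elasticity by Gamma-convergence. \emph{Arch. Ration. Mech. Anal.}, 180:183--236, 2006.

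\bibitem{KMballs} M.~Kr\"omer and S.~M\"uller. Scaling of the elastic energy of small balls for maps between manifolds with different curvature tensors. arXiv:2103.15387.

\bibitem{KM} M.~Kr\"omer and S.~M\"uller. Non-Euclidean elasticity for rods and almost isometric embeddings of geodesic tubes. arXiv:2512.00643, 2025.

\bibitem{KS} R.~Kupferman and J.~P. Solomon. A Riemannian approach to reduced plate, shell, and rod theories. \emph{J. Funct. Anal.}, 266:2989--3039, 2014.

\bibitem{LP} M.~Lewicka and M.~R. Pakzad. Scaling laws for non-Euclidean plates and the $W^{2,2}$ isometric immersions of Riemannian metrics. \emph{ESAIM Control Optim. Calc. Var.}, 17:1158--1173, 2011.

\bibitem{Luckhaus} S.~Luckhaus. Partial H\"older continuity for minima of certain energies among maps into a Riemannian manifold. \emph{Indiana Univ. Math. J.}, 37:349--367, 1988.

\bibitem{MS} C.~Maor and A.~Shachar. On the role of curvature in the elastic energy of non-Euclidean thin bodies. \emph{J. Elasticity}, 134:149--173, 2019.

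\bibitem{Mielke} A.~Mielke. Saint-Venant's problem and semi-inverse solutions in nonlinear elasticity. \emph{Arch. Rational Mech. Anal.}, 102:205--229, 1988.

\bibitem{Monneau} R.~Monneau. Justification of the nonlinear Kirchhoff--Love theory of plates as the application of a new singular inverse method. \emph{Arch. Ration. Mech. Anal.}, 169:1--34, 2003.

\bibitem{MoraScardia} M.~G. Mora and L.~Scardia. Convergence of equilibria of thin elastic plates under physical growth conditions for the energy density. \emph{J. Differential Equations}, 252:35--55, 2012.

\bibitem{NS} S.~Neukamm and M.~Sch\"affner. Quantitative homogenization in nonlinear elasticity for small loads. \emph{Arch. Ration. Mech. Anal.}, 230:343--396, 2018.

\bibitem{Simon} L.~Simon. \emph{Theorems on Regularity and Singularity of Energy Minimizing Maps}. Birkh\"auser, 1996.

\bibitem{Zhang} K.~Zhang. Energy minimizers in nonlinear elastostatics and the implicit function theorem. \emph{Arch. Rational Mech. Anal.}, 114:95--117, 1991.

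\end{thebibliography}

\end{document}
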